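\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Hyp}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Sm}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\h}{\mathfrak h}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\Re}{\operatorname{Re}}
\begin{document}
\title[Diffusion in an Ergodic Potential]{Diffusion for a Quantum Particle in an Ergodic Potential coupled to a Heat Bath}
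\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider a quantum particle in $\R^d$ with a dipole coupling to a Bose field at positive temperature, that is, the Caldeira--Leggett model or quantum Langevin equation. The particle moves in a stationary ergodic potential which is bounded with all its derivatives. We prove that the diffusively rescaled position converges to a non-degenerate Brownian motion, and that the Einstein relation holds in linear response. The strength of the potential, the coupling constant and the temperature are arbitrary, and no Markov approximation is made. The proof compares the unitary dynamics, uniformly in time, with the powers of a contraction built from the vacuum projections of the incoming and outgoing radiation. We show that this contraction is uniformly elliptic, and then we homogenize it.
\end{abstract}
\maketitle

\section{Introduction}
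A particle in contact with a heat bath is expected to forget its initial state. For a confined particle this is return to equilibrium. A particle that travels through a periodic or disordered medium has no equilibrium state to return to, and its position should perform a Brownian motion instead. We prove the second statement for the standard Hamiltonian model of quantum friction \cite{FKM,CL}.

The confined version of this model was treated by K\"onenberg \cite{K}, building on \cite{M,S}. There the potential is harmonic up to a bounded perturbation $V$. Dyson's expansion in $V$ converges uniformly in time if $V$ is small compared with the decay rate of the damped oscillator. We remove both the harmonic trap and the smallness condition. Without the trap, the cosine potential has been studied by expansions in $V$ \cite{FZ,CLL}. For the classical Langevin equation, diffusion is known in random \cite{PV} and in periodic potentials \cite{HP,OP}.

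Diffusion was derived from Hamiltonian quantum dynamics in \cite{DFP,DF,DK}, and the Einstein relation in \cite{DFS}. These papers concern a different model: a heavy particle on a lattice, with a weak local coupling to the bath and without disorder. With disorder, Fr\"ohlich and Schenker \cite{FS} proved diffusion for a Lindblad equation. To our knowledge, no central limit theorem was known for the quantum Langevin equation in a periodic or random potential.

Theorem \ref{main} provides such a theorem in every dimension, for every non-zero coupling and every positive temperature. The diffusion matrix is strictly positive, so that arbitrarily weak friction destroys Anderson localization. It never exceeds the diffusion constant of the free particle. Corollary \ref{einstein} identifies it with temperature times mobility.

The obstacle is that thermal quantum noise is not white, so there is no Markov process to homogenize. We construct a substitute. Let $P_s$ project onto the vectors in which the radiation arriving after time $s$ is unexcited, and let $Q_s$ do the same for the radiation that has left before time $s$. Let $Z$ be the evolution over a long time $\tau$, interrupted once by a product $Q_TP_{-T}$. Theorem \ref{approx} shows that the powers of $Z$ reproduce the dynamics uniformly in time, and that $1-Z$ is uniformly elliptic. Ellipticity is the non-perturbative step. By compactness it reduces to a Liouville theorem, Lemma \ref{liouville}: a vector of polynomial growth without incoming or outgoing excitations is a multiple of the equilibrium vector.

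Several ideas are borrowed. The compression by incoming and outgoing projections goes back to Lax and Phillips \cite{LP}, whose theory was applied to classical dissipative systems in \cite{JP}. Products of projections measure a gap in the detectability lemma \cite{AALV}. The compactness argument is in the spirit of \cite{AL}, and the use of correctors is standard \cite{PV}. We construct the equilibrium vector with Hastings' belief propagation equation \cite{Ha}. The upper bound on the diffusion matrix is a version of the Lyons--Zheng decomposition \cite{LZ}.

\subsection{Organization of the Paper}
The next subsection defines the model and a class of smooth operators. Section \ref{sec2} contains the main results and derives them from statements about one fixed potential. These statements are proved in Section \ref{sec3}, which uses no ergodicity. The appendix quotes the facts we need from Araki's perturbation theory.

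\subsection{Notation and Definition}
Planck's constant and the mass are one. The formal Hamiltonian is that of \cite{K} without the trap,
\[
H=\tfrac12p^2+V(q)+H_f+\lambda\sum_{j=1}^dq_j\varphi_j+Rq^2 .
\]
There is one massless scalar field on $\R^3$ for each coordinate, and $\omega$ is the boson energy. The Segal field $\varphi_j$ has form factor $\omega^{-1/2}\hat\rho(\omega)$, and $R=\frac12\lambda^2\|\omega^{-1}\hat\rho\|^2_{L^2(\R^3)}$.

\begin{Hyp}\label{H1}
We have $\lambda\ne0$ and $0<\beta<\infty$. The function $\hat\rho$ is an even, strictly positive Schwartz function on $\R$.
\end{Hyp}

Fix arbitrary constants $C_0,C_1,\dots$. Let $\V$ be the set of real $V\in C^\infty(\R^d)$ with $\|\partial^\alpha V\|_\infty\le C_{|\alpha|}$ for all $\alpha$. It is compact for locally uniform convergence. Put $\theta_yV=V(\cdot+y)$.

\begin{Hyp}\label{H2}
The potential has a law $\Pb$ on $\V$ which is invariant and ergodic under $(\theta_y)_{y\in\R^d}$.
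\end{Hyp}

This covers smooth periodic, quasi-periodic and bounded alloy-type potentials, after the usual random shift. Eliminating the fields from the Heisenberg equations gives the quantum Langevin equation \cite{FKM,FLO},
\begin{equation}\label{QLE}
\ddot q(t)+\int_{-\infty}^t\gamma(t-s)\dot q(s)\,ds+\nabla V(q(t))=\xi(t).
\end{equation}
Here $\gamma(t)=2\pi\lambda^2\int_\R\hat\rho(\omega)^2\cos(\omega t)\,d\omega$. The noise $\xi$ is Gaussian with spectral density $2\pi\lambda^2\hat\rho^2\,\omega/(1-e^{-\beta\omega})$. Define
\[
\mu(\omega)=\Big(-i\omega+\int_0^\infty\gamma(t)e^{i\omega t}dt\Big)^{-1},\qquad
\nu=\pi^{-1}\Re\mu=2\pi\lambda^2\hat\rho^2|\mu|^2 .
\]
Then $\sqrt\nu$ is an even, strictly positive Schwartz function. Moreover $\int\nu=1$, because $\mu$ is analytic in the upper half plane and $\mu\sim i/\omega$. We write $\hat h(\omega)=\int e^{i\omega t}h(t)\,dt$. For $t>0$, the velocity of the free particle after a unit kick is $\hat\nu(t)$. Its diffusion constant is $D_0=\pi\nu(0)/\beta$.

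As in \cite[Section 4]{K}, we take the thermal representation of the linear problem and add $V$ as a bounded perturbation. Let $\mathcal F$ be the Bose Fock space over $\h=L^2(\R,d\omega;\C^d)$, with vacuum $\Omega_\h$ and fields $\Phi(f)=a(f)+a^*(f)$. For scalar $f$, the symbol $\Phi(f)$ denotes the vector $(\Phi(fe_j))_{j\le d}$. Introduce the Schwartz functions
\[
v_\pm=\Big(\frac{\pm\omega\,\nu(\omega)}{1-e^{\mp\beta\omega}}\Big)^{1/2},\qquad
v=\frac{v_++v_-}2,\qquad u=\frac{v_+-v_-}{2i\omega}.
\]
They satisfy $v_-(\omega)=v_+(-\omega)=e^{-\beta\omega/2}v_+(\omega)$ and $v_+^2-v_-^2=\omega\nu$. On $\K=L^2(\R^d;\mathcal F)$, with variable $x$ and $K=-i\nabla_x$, put
\[
q_\pm=x\pm\Phi(u),\qquad L^0=d\Gamma(\omega)+K\cdot\Phi(v),\qquad L=L^0+V(q_+)-V(q_-).
\]
The operator $L^0$ is self-adjoint, being a van Hove Hamiltonian for each value of $K$. Let $q^0_\pm(t)$ and $q_\pm(t)$ be the Heisenberg evolutions under $L^0$ and $L$. Direct calculation gives $[q^0_+(s),q_-^0(t)]=0$ and
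\begin{equation}\label{free}
\begin{gathered}
\dot q^0_\pm(t)=\Phi(e^{it\omega}v_\pm)\pm\tfrac12\hat\nu(t)K,\\
[q^0_{\pm,j}(s),\dot q^0_{\pm,l}(t)]=\pm i\delta_{jl}\hat\nu(t-s).
\end{gathered}
\end{equation}
Let $\Omega_0$ be the constant function $x\mapsto\Omega_\h$. In $\Omega_0$ the velocity $\dot q^0_+$ is Gaussian with spectral density $v_+^2$. Thus $q_+^0$ is the thermal solution of \eqref{QLE} for $V=0$.

The position of the particle is $q(t)=q_+(t)$. The algebra of observables is $\M=\{e^{ik\cdot q^0_+(t)}\}''$, and the $q_-^0(t)$ are affiliated with its commutant. The unitary $U_t=e^{itL}e^{-itL^0}$ solves $\dot U_t=iU_tI_t$, where $I_t=V(q^0_+(t))-V(q^0_-(t))$. It is a product of elements of $\M$ and $\M'$, so the dynamics preserves $\M$. By \eqref{free},
\begin{equation}\label{duh}
\dot q(t)=\dot q^0_+(t)-\int_0^t\hat\nu(t-s)\nabla V(q(s))\,ds .
\end{equation}

Two antiunitary involutions $J$ and $\Theta$ act as complex conjugation on $L^2(\R^d)$. On $\mathcal F$ they are the second quantizations of $f\mapsto\overline{f(-\,\cdot)}$ and $f\mapsto-\bar f$, respectively. We have
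\[
JLJ=-L,\qquad Jq_\pm J=q_\mp,\qquad \Theta L\Theta=L,\qquad \Theta q_\pm\Theta=q_\pm .
\]

\emph{Smooth operators.} We call $X=k\cdot x+z\cdot K+\Phi(f)$, with $k,z\in\R^d$, a \emph{linear} operator, and put $|X|=|k|+|z|+\|f\|$. It is \emph{invariant} if $k=0$. Commutators of linear operators are scalars. The free evolution changes $X$ by an invariant linear operator whose size is polynomial in $t$.

Let $\Sm$ be the Fr\'echet $*$-algebra of bounded operators $Y$ which are smooth under conjugation by the $e^{iX}$, with finite norms
\[
\|Y\|_j=\sup\{\|\ad_{X_1}\cdots\ad_{X_l}Y\|:\ l\le j,\ |X_i|\le1\}.
\]
Put $\K_m=\la x\ra^{-m}\K$ for $m\in\mathbb Z$. Let $\D_m$ be the space of $\psi\in\K_m$ such that, for each $j$, the vector $X_1\cdots X_j\psi$ is bounded in $\K_m$ as the $X_i$ range over the invariant linear operators with $|X_i|\le1$. We fix $n=d+2$, so that $\Omega_0\in\D_{-n}$. The following facts are used throughout.
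\begin{enumerate}
\item[(S1)] The Landau--Kolmogorov inequality and polarization give $\|Y\|_j^2\le C\|Y\|\,\|Y\|_{2j}$. Hence a family which is $O(t^{-\infty})$ in norm and polynomially bounded in $\Sm$ is $O(t^{-\infty})$ in $\Sm$.
\item[(S2)] For $F\in C_b^\infty$, the operators $F(q^0_\pm(t))$, $U_t$ and $F(q_\pm(t))$ are polynomially bounded in $\Sm$. Indeed, conjugation by $e^{iX}$ only shifts the arguments of $F$ and $V$. Duhamel's formula, whose propagators are unitary, bounds the derivatives. In the same way $e^{i(X+Y)}\in\Sm$ for self-adjoint $Y\in\Sm$.
\item[(S3)] By commuting the weight through $Y\in\Sm$, one sees that $Y$ acts on $\K_m$ with norm at most $C\|Y\|_{|m|}$. The same holds for the weights $\la x-y\ra$ and $\la q_\pm\ra$. A bounded sequence in $\Sm$ which converges strongly on $\K$ converges strongly on every $\K_m$.
\item[(S4)] The space $\D_m$ is preserved by $\Sm$, $J$ and $e^{itL}=U_te^{itL^0}$, with polynomial bounds in $t$. The operators $\la q_\pm\ra^{-n}$ map $\D_m$ into $\D_{m+n}$.
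\end{enumerate}
All constants are uniform in $V\in\V$. A family of operators $Y^V$ is \emph{covariant} if $e^{iy\cdot K}Y^Ve^{-iy\cdot K}=Y^{\theta_yV}$.

\section{Diffusion in an Ergodic Potential}\label{sec2}
\subsection{Statements and Discussions}
\begin{Thm}[Diffusion]\label{main}
Assume Hypotheses \ref{H1} and \ref{H2}. There is a non-random real symmetric matrix $D$, with $0<D\le D_0\mathbf 1$, which has the following property. Let $\psi\in\K$ be a unit vector, which may depend measurably on $V$. Let $0=t_0<t_1<\dots<t_r$ and $k_1,\dots,k_r\in\R^d$, and put $\tilde k_j=k_j+\dots+k_r$. Then, in $L^1(\Pb)$,
\begin{multline}\label{clt}
\lim_{\ep\to0}\big\la\psi,e^{i\ep k_1\cdot q(t_1/\ep^2)}\cdots e^{i\ep k_r\cdot q(t_r/\ep^2)}\psi\big\ra\\
=\exp\Big(-\sum_{j=1}^r(t_j-t_{j-1})\,\tilde k_j\cdot D\tilde k_j\Big).
\end{multline}
\end{Thm}

The limit is the characteristic function of a Brownian motion with covariance $2Dt$. In particular, the law of $q(t)/\sqrt t$ converges to $N(0,2D)$ in probability. By convexity the theorem holds for all normal states of $\M$.

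For a fixed periodic potential no average is needed. To see this, choose $\psi^{\theta_yV}=e^{iy\cdot K}\psi$ for $y$ in a fundamental domain. The left side of \eqref{clt} then depends on $y$ only through a phase which tends to one.

Let $\la\,\cdot\,\ra_\beta$ be the equilibrium expectation per particle, defined in \eqref{eqexp} below. Suppose a weak potential $e^{-i\kappa\cdot q}$ is switched on at time zero. By Kubo's formula, the response of $e^{i\kappa\cdot q(t)}$ is
\[
R_\kappa(t)=i\int_0^t\big\la[e^{-i\kappa\cdot q},e^{i\kappa\cdot q(s)}]\big\ra_\beta\,ds .
\]
\begin{Cor}[Einstein Relation]\label{einstein}
For $t>0$ and $k\in\R^d$,
\[
\lim_{\ep\to0}R_{\ep k}(t/\ep^2)=-\beta\,(1-e^{-t\,k\cdot Dk}).
\]
\end{Cor}
This is the linear response of $\partial_t\varrho=\nabla\cdot(D\nabla\varrho+\varrho M\nabla U)$ to a potential $U$, with mobility $M=\beta D$.

We do not prove almost sure convergence, a rate, or convergence of moments. Initial states are normal in the thermal representation, as in \cite{K}. This includes every localized preparation of the equilibrium. Factorized initial states of the bare Hamiltonian are not discussed.

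\subsection{Auxiliary Statements}
The first five statements hold for every $V\in\V$ and are proved in Section \ref{sec3}. The operators $P_s$, $Q_s$ and $S$ below are covariant and strongly continuous in $V$.

\begin{Lemma}\label{proj}
There are orthogonal projections $P_s$ and $Q_s=\Theta P_{-s}\Theta$, $s\in\R$, which commute with $J$ and are polynomially bounded in $\Sm$, such that:
\begin{enumerate}
\item $P_s$ increases and $Q_s$ decreases with $s$. Conjugation by $e^{itL}$ maps them to $P_{s+t}$ and $Q_{s+t}$.
\item As $s\to\infty$, $P_s$ stays bounded in $\Sm$ and tends strongly to $1$.
\item For fixed $r$ and $s\to\infty$, $[P_s,Q_r]=O(s^{-\infty})$ in $\Sm$.
\end{enumerate}
\end{Lemma}

\begin{Lemma}\label{equil}
There is an $S\in\Sm$, invertible in $\Sm$ and commuting with $J$ and $\Theta$, such that $\Omega=S\Omega_0$ is fixed by all $e^{itL}$, $P_s$ and $Q_s$. Let $Y=\varphi(q_+)e^{iX}$, where $\varphi\in C_b^\infty$ and $X$ is a real linear combination of increments of $q^0_+$. Then for every real Gaussian $g$,
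\begin{equation}\label{KMS}
\int g(t)\,e^{itL}Y\Omega\,dt=\int g(t+i\beta/2)\,e^{itL}JY^*\Omega\,dt .
\end{equation}
\end{Lemma}

Let $\mathcal N$ be the space of vectors in $\D_{-n}$ which are fixed by all $P_s$ and $Q_s$.

\begin{Lemma}\label{fields}
For Schwartz $f\in\h$ and $\sharp\in\{\inn,\out\}$ there are self-adjoint operators $\Phi^\sharp(f)$, real linear in $f$. Each is an invariant linear operator plus an element of $\Sm$. With $W^\sharp(f)=e^{i\Phi^\sharp(f)}$ the following holds.
\begin{enumerate}
\item For $\psi\in\mathcal N$, the map $f\mapsto e^{\|f\|^2/2}W^\sharp(f)\psi\in\K_{-n}$ is holomorphic and locally bounded in $\D_{-n}$, on every finite-dimensional complex space of Schwartz functions.
\item Let $h:\R\to\R^d$ be Schwartz, or bounded with compact support. Then $W^\sharp(\hat hv_+)\in\M$, $W^\sharp(\hat hv_-)\in\M'$, and
\begin{equation}\label{inout}
\begin{aligned}
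\Phi^\inn(\hat hv_\pm)&=\int h\cdot\dot q^0_\pm\,dt+\int_{-\infty}^0(h*\hat\nu)(t)\cdot\nabla V(q_\pm(t))\,dt,\\
\Phi^\out(\hat hv_\pm)&=\int h\cdot\dot q^0_\pm\,dt-\int_0^\infty(h*\hat\nu)(t)\cdot\nabla V(q_\pm(t))\,dt .
\end{aligned}
\end{equation}
\end{enumerate}
\end{Lemma}
Together with \eqref{duh} this gives
\[
\dot q(t)=\Phi^\inn(e^{it\omega}v_+)-\int_{-\infty}^t\hat\nu(t-s)\nabla V(q(s))\,ds ,
\]
which is \eqref{QLE} solved for the velocity.

\begin{Lemma}[Liouville Theorem]\label{liouville}
We have $\mathcal N=\C\Omega$. Moreover, $\la q_+\ra^{-n}\Omega$ is cyclic for $\M$.
\end{Lemma}

Write $\chi\in\K$ as $\chi=g\,\Omega_\h+\chi^\perp$, with $g\in L^2(\R^d)$ and $\chi^\perp(x)\perp\Omega_\h$. Our reference Dirichlet form is
\[
\En(\chi)=\|\chi^\perp\|^2+\|\min(|K|,1)\,g\|^2 .
\]

\begin{Thm}[Approximation by an Elliptic Contraction]\label{approx}
There is a $T\ge1$, independent of $V\in\V$, such that for $\tau\ge2T$ the contraction
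\[
Z=e^{-i\tau L/2}\,Q_TP_{-T}\,e^{-i\tau L/2}
\]
belongs to $\Sm$ and has the following properties.
\begin{enumerate}
\item For every $N$ there is a $C_N$, independent of $\tau$, such that
\begin{equation}\label{unif}
\sup_{m\ge0}\|Q_0(e^{-im\tau L}-Z^m)P_0\|\le C_N\tau^{-N}.
\end{equation}
\item There are $c_\tau,C_\tau>0$ such that $B=S^*(1-Z)S$ satisfies
\begin{equation}\label{ell}
\Re\la\chi,B\chi\ra\ge c_\tau\En(\chi),\qquad|\la\phi,B\chi\ra|^2\le C_\tau\En(\phi)\En(\chi).
\end{equation}
\end{enumerate}
\end{Thm}

We now pass to the environment. Put $\KK=L^2(\V,\Pb;\mathcal F)$, and identify $\eta\in\KK$ with the stationary field $\eta^V(x)=\eta(\theta_xV)$. Then $\E\|\eta^V\|_{\K_{-n}}^2=C\|\eta\|^2$. In this way $\Omega_0$ and $\Omega$ become elements of $\KK$.

The Bloch transform $(2\pi)^{-d/2}\int e^{i\kappa\cdot x}\eta_\kappa(\theta_xV)\,d\kappa$ is unitary from $L^2(d\kappa;\KK)$ onto $L^2(\Pb;\K)$. It decomposes a covariant family $Y$ into fibers $Y(\kappa)$, determined by
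\[
Y^V(e^{i\kappa\cdot x}\eta^V)=e^{i\kappa\cdot x}(Y(\kappa)\eta)^V .
\]
Multiplication by a plane wave shifts $\kappa$. Hence $Y(\kappa)$ is smooth in norm if $Y$ is bounded in $\Sm$. The fibers $e^{itL(\kappa)}$ are strongly continuous in $(t,\kappa)$. By continuity, \eqref{unif} and \eqref{ell} hold in every fiber. There $\En$ becomes the form $\En_\kappa$ with $K$ replaced by $\hat K+\kappa$, where $\hat K$ generates $\theta$. For covariant $Y$ we set
\begin{equation}\label{eqexp}
\la Y\ra_\beta=\la\Omega,Y(0)\Omega\ra_\KK\,/\,\|\Omega\|_\KK^2 .
\end{equation}

\begin{Lemma}\label{homog}
For each $\tau\ge2T$ there is a positive definite real quadratic form $A_\tau$ on $\R^d$ such that $Z^*(\ep k)^{m_\ep}\Omega\to e^{-tA_\tau(k)}\Omega$ in $\KK$ whenever $\ep^2m_\ep\to t$.
\end{Lemma}

\subsection{Proofs}
\begin{proof}[Proof of Lemma \ref{homog}]
Put $\kappa=\ep k$ and $R_\ep=\ep^2(\ep^2+1-Z^*(\kappa))^{-1}$. This is a contraction. Let $f_\ep\rightharpoonup f$ weakly in $\KK$, and write
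\[
\psi_\ep=R_\ep f_\ep=S(\kappa)\chi_\ep,\qquad\chi_\ep=\alpha_\ep\Omega_0+\ep\zeta_\ep,\qquad\zeta_\ep\perp\Omega_0 .
\]
For all $\phi\in\KK$,
\begin{equation}\label{weak}
\la S(\kappa)\phi,\psi_\ep\ra+\ep^{-2}\la\phi,B^*(\kappa)\chi_\ep\ra=\la S(\kappa)\phi,f_\ep\ra .
\end{equation}
The choice $\phi=\chi_\ep$ gives $\En_\kappa(\chi_\ep)\le C\ep^2$, and hence $\En_0(\zeta_\ep)\le C$. By ergodicity, $\En_0^{1/2}$ is a norm on $\Omega_0^\perp$. Let $\mathbb H$ be the completion. Along a subsequence, $\alpha_\ep\to\alpha$, $\zeta_\ep\rightharpoonup\zeta$ in $\mathbb H$, and $\chi_\ep\rightharpoonup\alpha\Omega_0$ in $\KK$.

Expand $B^*(\kappa)=B_0+\ep B_1+\ep^2B_2+O(\ep^3)$, where $B_j$ is homogeneous of degree $j$ in $k$. We have $\En_\kappa(\Omega_0)=|\kappa|^2$ for small $\kappa$. The second bound in \eqref{ell} therefore gives $B_0\Omega_0=B_0^*\Omega_0=0$ and
\[
|\la\phi,B_1\Omega_0\ra|+|\la\Omega_0,B_1\phi\ra|\le C\En_0(\phi)^{1/2}.
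\]
In particular $\la\Omega_0,B_1\Omega_0\ra=0$.

Multiply \eqref{weak} by $\ep$ and pass to the limit. This gives $\la\phi,B_0\zeta\ra=-\alpha\la\phi,B_1\Omega_0\ra$. By \eqref{ell} and the Lax--Milgram lemma, $\zeta=\alpha\zeta_k$ with a unique $\zeta_k\in\mathbb H$ that is linear in $k$. Next, $\phi=\Omega_0$ in \eqref{weak} gives
\[
\alpha(1+A)\|\Omega\|^2=\la\Omega,f\ra,\qquad
A=\frac{\la\Omega_0,B_2\Omega_0\ra+\la\Omega_0,B_1\zeta_k\ra}{\|\Omega\|^2}.
\]
The number $A=A_\tau(k)$ is quadratic in $k$, and the choice $f=\Omega$ shows that $1+A\ne0$. Thus $R_\ep f_\ep$ converges weakly to $(1+A)^{-1}$ times the projection of $f$ onto $\Omega$.

The same argument applies to $R_\ep^*$, and by duality its constant is $(1+\bar A)^{-1}$. Therefore $\|R_\ep\Omega\|^2=\la\Omega,R_\ep^*R_\ep\Omega\ra\to|1+A|^{-2}\|\Omega\|^2$. Hence $\Omega_\ep=(1+A)R_\ep\Omega\to\Omega$ in norm.

The map $J$ fixes $\Omega$ and takes $Z^*(\kappa)$ to $Z^*(-\kappa)$, so $A$ is real. For positivity take $f_\ep=\Omega$ and $\phi=\chi_\ep$ in \eqref{weak}. Since $\En_\kappa(\chi_\ep)\ge|\alpha_\ep|^2|\kappa|^2$, the limit gives $A\|\Omega\|^2\ge c_\tau|k|^2$.

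Finally, the resolvent equation reads $Z^*(\kappa)\Omega_\ep=(1-\ep^2A)\Omega_\ep+o(\ep^2)$. As $Z^*(\kappa)$ is a contraction, $m_\ep$ iterations prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the matrix $D$.} Let $\ep^2t_\ep\to t>0$, put $\kappa=\ep k$, and write $t_\ep=m_\ep\tau+r_\ep$ with $0\le r_\ep<\tau$. We have $e^{ir_\ep L(\kappa)}\Omega\to\Omega$ and $Q_0(\kappa)\Omega\to\Omega$. The adjoint of \eqref{unif} and Lemma \ref{homog} give
\[
\limsup_{\ep\to0}\big\|P_0(\kappa)e^{it_\ep L(\kappa)}\Omega-e^{-ta_\tau}\Omega\big\|\le C/\tau,\qquad a_\tau=A_\tau(k)/\tau ,
\]
with $C$ independent of $t$. Thus $\sup_{t>0}|e^{-ta_\tau}-e^{-ta_{\tau'}}|\to0$ as $\tau,\tau'\to\infty$. For $k\ne0$ we have $a_\tau>0$, so $\log a_\tau$ is a Cauchy family. Hence $a_\tau\to k\cdot Dk$ with $D$ positive definite, and
\[
P_0(\kappa)e^{it_\ep L(\kappa)}\Omega\to e^{-t\,k\cdot Dk}\Omega .
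\]
By Lemma \ref{proj}, $P_se^{itL}=e^{isL}P_0e^{i(t-s)L}P_0$ for $t\ge s$. Consequently, for every $s$ and every bounded family $\eta_\ep\in\KK$,
\begin{equation}\label{step}
P_0(0)\eta_\ep\to c\,\Omega\quad\Longrightarrow\quad P_s(0)e^{it_\ep L(\ep k)}\eta_\ep\to c\,e^{-t\,k\cdot Dk}\Omega .
\end{equation}

\emph{Step 2: several times.} Let $F_\ep\in\M\cap\Sm$ be the product in \eqref{clt}, and let $\Lambda$ be the right side of \eqref{clt}. Put $s_j=(t_j-t_{j-1})/\ep^2$. Since $e^{itL}\Omega=\Omega$, we have $F_\ep\Omega=e^{i\ep\tilde k_1\cdot x}\eta_\ep^V$ with
\[
\eta_\ep=e^{is_1L(\ep\tilde k_1)}e^{i\ep k_1\cdot\Phi(u)}\cdots e^{is_rL(\ep\tilde k_r)}e^{i\ep k_r\cdot\Phi(u)}\Omega .
\]
The factors $e^{i\ep k_j\cdot\Phi(u)}$ tend strongly to $1$ and commute with $P_0(0)$ up to $O(\ep)$. Applying \eqref{step} $r$ times gives $P_s(0)\eta_\ep\to\Lambda\Omega$ for every $s$.

\emph{Step 3: initial states.} Let $Y=G\la q_-\ra^{-n}$, where $G$ is a polynomial in the unitaries $e^{ik\cdot q^0_-(t)}$. Then $Y\in\M'$, and $\phi=Y^*Y\Omega\in\D_n$ by (S4). Therefore
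\[
\la Y\Omega,F_\ep Y\Omega\ra=\la e^{-i\ep\tilde k_1\cdot x}\phi,\eta_\ep^V\ra .
\]
Split $\eta_\ep$ by means of $P_s(0)$. The part $P_s(0)\eta_\ep$ contributes $\Lambda\|Y\Omega\|^2$ in the $L^1(\Pb)$ limit. As $\ep\to0$, the remainder is at most $C(\E\|(1-P_s)\phi\|^2_{\K_n})^{1/2}$ in $L^1(\Pb)$. This tends to zero as $s\to\infty$, by Lemma \ref{proj}(2) and (S3).

By Lemma \ref{liouville}, conjugated with $J$, there is a countable family of such $Y$ for which the vectors $Y\Omega$ are dense in $\K$ for every $V$. Outside an event of probability $\delta$, the vector $\psi$ lies within $\delta$ of one of finitely many of them. Since $F_\ep$ is unitary, \eqref{clt} follows.

\emph{Step 4: the upper bound.} By Lemma \ref{fields}(1), the function $e^{\|f\|^2/2}\la W^\sharp(f)\ra_\beta$ is holomorphic in $f$. Its complex conjugate is its value at $-f$, so it is constant. Hence $\la\Phi^\sharp(f)^2\ra_\beta=\|f\|^2$.

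Take $h=k1_{[0,t]}$ and $f_t=\hat hv_+$. Let $G(s)=\int_0^s\hat\nu$. This function is odd and converges rapidly at $\pm\infty$. Equations \eqref{duh} and \eqref{inout} give
\begin{align*}
\Delta_t&:=k\cdot(q(t)-q_-)\\
&=\tfrac12\big(\Phi^\inn(f_t)+\Phi^\out(f_t)\big)+2k\cdot\Phi(u)-\int b_t(s)\,k\cdot\nabla V(q(s))\,ds .
\end{align*}
Here $2b_t(s)=G(t-s)-G(s)$ on $(0,t)$, and $2|b_t(s)|=|G(t-s)+G(s)|$ elsewhere. So $\int|b_t|$ is bounded in $t$. Since $\|f_t\|^2/t\to2\pi v_+(0)^2|k|^2=2D_0|k|^2$, we obtain $\limsup\la\Delta_t^2\ra_\beta/t\le2D_0|k|^2$.

On the other hand, $q(t)$ commutes with $q_-$. Step 2 with $r=1$ therefore gives $\la e^{i\Delta_t/\sqrt t}\ra_\beta\to e^{-k\cdot Dk}$. From $1-\cos y\le y^2/2$ we get $1-e^{-k\cdot Dk}\le D_0|k|^2$. Let $k\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{einstein}]
Let $m_\kappa$ be the normalized spectral measure of $L(\kappa)$ in the vector $\eta=e^{i\kappa\cdot\Phi(u)}\Omega$. Equation \eqref{KMS} with $Y=e^{i\kappa\cdot q}$ says that $e^{-\beta L(\kappa)/2}\eta=e^{-i\kappa\cdot\Phi(u)}\Omega$. Hence $\int e^{-\beta E}dm_\kappa=1$. The two terms of the commutator in $R_\kappa$ have expectations $\int e^{isE}dm_\kappa$ and $\int e^{isE}e^{-\beta E}dm_\kappa$, so
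\[
R_\kappa(t)=\int(e^{itE}-1)\,\frac{1-e^{-\beta E}}E\,dm_\kappa(E).
\]
By \eqref{step}, $\int e^{itE/\ep^2}dm_{\ep k}\to e^{-t\,k\cdot Dk}$ for all $t>0$. In particular $m_{\ep k}\to\delta_0$ weakly. It follows that
\[
\int\Big|\frac{1-e^{-\beta E}}{\beta E}-1\Big|\,dm_{\ep k}\le\int|1-e^{-\beta E}|\,dm_{\ep k}=2\int(1-e^{-\beta E})_+\,dm_{\ep k}\to0 .
\]
This proves the claim.
\end{proof}

\section{Incoming and Outgoing Radiation}\label{sec3}
In this section $V\in\V$ is arbitrary. We prove Lemmas \ref{proj}--\ref{liouville} and Theorem \ref{approx}.

\subsection{Auxiliary Statements}
Let $\Sm^\flat$ be the set of $Y\in\Sm$ such that, for each $j$, the operator $X_1\cdots X_jY$ is bounded in $\Sm$ as the $X_i$ range over the invariant linear operators with $|X_i|\le1$. It is a two-sided ideal of $\Sm$, and its elements map $\K_m$ into $\D_m$.

\begin{Lemma}\label{smooth}
Let $s<r$ and $\Xi=Q_rP_s$. Then $\Xi\in\Sm^\flat$, and $e^{itL}\Xi\in\Sm$ for every $t$. For every $R$, the set
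\[
\{1_{|x|\le R}\,\Xi^V\psi:\ V\in\V,\ \|\psi\|_{\K_{-n}}\le1\}
\]
is relatively compact in $\K$.
\end{Lemma}

\begin{Lemma}\label{coercive}
If $Y\in\Sm$ and $Y\Omega_0=0$, then
\begin{equation}\label{rel}
\|Y\chi\|^2\le C\|Y\|_n^2\,\En(\chi).
\end{equation}
Moreover, there are $T\ge1$ and $C$ such that for all $V\in\V$ and $\psi\in\K$,
\begin{equation}\label{coer}
\En(S^{-1}\psi)\le C\,\ell(\psi)^2,\qquad\ell(\psi)^2:=\|\psi\|^2-\|Q_TP_{-T}\psi\|^2 .
\end{equation}
\end{Lemma}

\subsection{Proofs}
Write $f(\omega)=(2\pi)^{-1/2}\int e^{i\omega s}\check f(s)\,ds$. We say that $f$ \emph{lives on} $I\subset\R$ if $\check f$ is supported in $I$. Multiplication by $e^{it\omega}$ shifts $\check f$ by $t$.

For a closed subspace $\mathfrak e\subset L^2(\R)$, let $\pi_{\mathfrak e}$ be the projection onto $\mathfrak e$. Let $\Pi_{\mathfrak e}$ be the projection onto the vectors with no bosons in $\mathfrak e\otimes\C^d$. Every linear operator is the sum of one commuting with $\Pi_{\mathfrak e}$ and a field whose powers are bounded on its range. Hence $\Pi_{\mathfrak e}\in\Sm$. For $X=x+cK+\Phi(f)$, with $c\in\R$ and scalar $f$, we have
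\begin{equation}\label{comm}
\|[V(X),\Pi_{\mathfrak e}]\|\le C\|\pi_{\mathfrak e}f\| .
\end{equation}
To see this, write $X=X_1+X_2$ with $X_2=\Phi(\pi_{\mathfrak e}f)$. All components of $X_1$ and $X_2$ commute, and $V(X_1)$ commutes with $\Pi_{\mathfrak e}$. Finally, $|V(X)-V(X_1)|\le C|X_2|$ in the joint functional calculus.

\begin{proof}[Proof of Lemma \ref{proj}]
We have $i[L^0,a(f)]=a(i\omega f)-i\la f,v\ra\cdot K$. Therefore the limits of $e^{itL^0}a(e^{-it\omega}f)e^{-itL^0}$ as $t\to-\infty$ and $t\to+\infty$ are
\begin{gather*}
a_0^\inn(f)=a(f)+\la f,l^\inn\ra\cdot K,\qquad a_0^\out(f)=a(f)+\la f,l^\out\ra\cdot K,\\
\check l^\inn(s)=i\int_s^\infty\check v,\qquad\check l^\out(s)=-i\int_{-\infty}^s\check v .
\end{gather*}
Let $P_s^0$ be the projection onto the joint kernel of the $a_0^\inn(f)$ with $f$ living on $(s,\infty)$. Then $Q^0_s=\Theta P^0_{-s}\Theta$ is the corresponding projection for $a_0^\out$ and $(-\infty,s)$.

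The projection $P_s^0$ is the vacuum projection of $(s,\infty)$ conjugated by a unitary $e^{iK\cdot\Phi(f_s)}$. Here $f_s$ lives on $(s,\infty)$ and $\|f_s\|=\|1_{(s,\infty)}\check l^\inn\|$. This conjugation maps linear operators to linear operators. So $P^0_s$ is polynomially bounded in $\Sm$, it commutes with $J$, and it satisfies (1) and (2) with $L^0$ in place of $L$. Also $[P^0_s,Q_r^0]=0$ for $r\le s$, since different modes are involved.

The functions $\check u$ and $\check l^\inn$ decay rapidly at $+\infty$. Hence \eqref{comm} gives
\[
\|[I_t,P^0_s]\|=\|[I_0,P^0_{s-t}]\|=O(\la s-t\ra^{-\infty}),\qquad t\le s .
\]
By Cook's argument, the norm limits
\[
P_s=\lim_{t\to-\infty}U_tP_s^0U_t^*,\qquad Q_s=\lim_{t\to+\infty}U_tQ^0_sU_t^*
\]
exist, uniformly in $V$ and faster than any power of $t$. By (S1) and (S2) they exist in $\Sm$ and are polynomially bounded in $s$. In the same way, $P_s-P_s^0=O(s^{-\infty})$ in $\Sm$ as $s\to\infty$. This gives (2).

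Item (1) follows from $U_tP^0_sU_t^*=e^{itL}P^0_{s-t}e^{-itL}$. For (3), put $a=(s-r)/2$. Then $\|[P_s,Q_r]\|=\|[P_a,Q_{-a}]\|=O(a^{-\infty})$, and (S1) applies. The symmetries, covariance and strong continuity in $V$ are inherited from $U_t$ and $P_s^0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{equil}]
Let $L_\sigma$ be the Liouvillean of $\sigma V$. The function $b(t)=\pi^{-1}\log\coth(\pi|t|/\beta)$ is even and integrable, and it decays exponentially. Its Fourier transform is $\tanh(\beta E/4)/E$. Define $S=S_1$ by $S_0=1$ and
\[
\partial_\sigma S_\sigma=-\Big(\int b(t)\,e^{itL_\sigma}\big(V(q_+)+V(q_-)\big)e^{-itL_\sigma}\,dt\Big)S_\sigma .
\]
By (S2), $S$ and $S^{-1}$ belong to $\Sm$. They commute with $J$ and $\Theta$, and they are covariant and strongly continuous in $V$.

Assume first that $V$ and $\varphi$ are periodic. Periodic vectors form the space $L^2(\mathbb T;\mathcal F)$ over a torus $\mathbb T$. All our operators act on this space by the same formulas, and $\Omega_0$ is normalizable in it. Consider the algebra generated by the $e^{iX}$ with $X=\sum_jk_j\cdot q^0_+(t_j)$, where $k=\sum_jk_j$ lies in the dual lattice. With $\phi(\omega)=\sum_jk_je^{it_j\omega}$, equation \eqref{free} gives
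\begin{multline*}
e^{itL^0}e^{iX}\Omega_0=\exp\Big(ik\cdot x+\mathrm{pv}\!\int\frac{2k\cdot\phi\,e^{it\omega}v_+v-|\phi|^2v_+^2-|k|^2v^2}{2\omega^2}\,d\omega\Big)\\
\times\exp\Big(a^*\Big(\frac{e^{it\omega}\phi v_+-kv}{\omega}\Big)\Big)\Omega_\h .
\end{multline*}
These vectors are total, because $v_+>0$. The vector $e^{itL^0}Je^{-iX}\Omega_0$ is given by the same formula with $v_-$ in place of $v_+$. Since $v_-=e^{-\beta\omega/2}v_+$ and $|\phi|^2$ is even, it is the analytic continuation of the displayed vector to $t+i\beta/2$. So $\Omega_0$ is a KMS vector with modular operator $e^{-\beta L^0}$ and modular conjugation $J$.

Apply Theorem \ref{araki} with the perturbation $\sigma V(q_+)$. The perturbed vectors satisfy $e^{-\beta L_\sigma/2}V(q_+)\Omega_\sigma=V(q_-)\Omega_\sigma$, and hence
\[
\partial_\sigma\Omega_\sigma=-\frac{1-e^{-\beta L_\sigma/2}}{L_\sigma}V(q_+)\Omega_\sigma=-\frac{\tanh(\beta L_\sigma/4)}{L_\sigma}\big(V(q_+)+V(q_-)\big)\Omega_\sigma .
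\]
As $L_\sigma\Omega_\sigma=0$, this gives $\Omega_\sigma=S_\sigma\Omega_0$. Thus $\Omega$ is invariant, and \eqref{KMS} follows from Cauchy's theorem. On the torus, $\|(1-P_s)\Omega\|$ does not depend on $s$, by Lemma \ref{proj}(1), and it tends to zero as $s\to\infty$. So $P_s\Omega=\Omega$, and $Q_s\Omega=\Omega$ by time reversal.

General $V$ and $\varphi$ are local limits of periodic functions with uniformly bounded derivatives. Since $e^{itL^0}\Omega_0=\Omega_0$, each identity of the lemma has the form $Y_1\Omega_0=Y_2\Omega_0$ with $Y_i\in\Sm$. Along the approximation the $Y_i$ are bounded in $\Sm$ and converge strongly. By (S3) the identities pass to the limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fields}]
We treat the incoming fields, the outgoing ones being analogous. Let $\Phi_0^\inn(f)=a_0^\inn(f)+a_0^\inn(f)^*$. Then
\[
U_t\Phi_0^\inn(f)U_t^*=\Phi_0^\inn(f)+i\int_0^tU_s[I_s,\Phi_0^\inn(f)]U_s^*\,ds .
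\]
The scalar commutators $[q^0_\pm(s),\Phi^\inn_0(f)]$ decay rapidly as $s\to-\infty$. Thus the integral converges in $\Sm$ as $t\to-\infty$, continuously in the Schwartz function $f$. We define $\Phi^\inn(f)$ as the limit. The exponentials converge in norm.

By \eqref{free} and the decay of $\hat\nu$, we have $\Phi_0^\inn(\hat hv_\pm)=\int h\cdot\dot q^0_\pm\,dt$. Inserting the commutators \eqref{free} proves (2).

If $f$ lives on $(s,\infty)$, then $e^{\|f\|^2/2}e^{i\Phi_0^\inn(f)}P_s^0=e^{ia_0^\inn(f)^*}P^0_s$ is holomorphic in $f$. Conjugate by $U_t$ and let $t\to-\infty$. It follows that $e^{\|f\|^2/2}W^\inn(f)P_s$ is holomorphic, and it is locally bounded in $\Sm$ by (S2). With (S3) and (S4) this proves (1) when $\check f$ has compact support. The general case follows by approximation and Vitali's theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{liouville}]
Call $\hat hv_+$ a \emph{left} and $\hat hv_-$ a \emph{right} test function if $h$ is real and $\hat h\in C_c^\infty$.

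\emph{Step 1: irreducibility.} Let $\mathcal R$ be the von Neumann algebra generated by $\M$ and the operators $W^\inn(f)$, $W^\out(f)$ with $f$ right. We claim that $\mathcal R=\mathcal B(\K)$.

Subtracting the two equations \eqref{inout} shows that $\mathcal R$ contains the bounded operators $\int(h*\hat\nu)\cdot\nabla V(q_-(t))\,dt$. As $\nu>0$, it contains every $\nabla V(q_-(t))$. By \eqref{inout} again, $\mathcal R$ contains $\exp(i\int h\cdot\dot q^0_\pm\,dt)$ for both signs. For $h_m=h(\cdot/m)$ we have
\[
\int h_m\cdot(\dot q^0_+-\dot q^0_-)\,dt=\Phi\big(\hat h_m(v_+-v_-)\big)+\Big(\int h_m\hat\nu\,dt\Big)\cdot K .
\]
The test function on the right has norm $O(m^{-1/2})$, and the coefficient of $K$ tends to $2\pi\nu(0)h(0)$. Hence $e^{iz\cdot K}\in\mathcal R$ for all $z$. By \eqref{free}, $e^{i\Phi(f)}\in\mathcal R$ for left and right $f$. Since $v_+^2-v_-^2=\omega\nu$, every $f\in C_c^\infty(\R\setminus\{0\};\C^d)$ is the sum of a left and a right test function. So $\mathcal R$ contains all Weyl operators. With $e^{ik\cdot q_+}$ it also contains $e^{ik\cdot x}$, and the claim follows.

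\emph{Step 2: a graph.} Put $w=\la q_+\ra^{-n}$. For $\psi\in\mathcal N$ let $\mathcal G_\psi\subset\K\oplus\K$ be the closure of
\[
\{(Gw\psi,Gw\Omega):G\in\M\}.
\]
Let $(\phi,\phi')\perp\mathcal G_\psi$ and $G\in\M$. By Lemma \ref{fields}(1) and (S4), the function
\[
F(f)=e^{\|f\|^2/2}\big(\la\phi,GwW^\sharp(f)\psi\ra+\la\phi',GwW^\sharp(f)\Omega\ra\big)
\]
is holomorphic. It vanishes for left $f$, since then $wW^\sharp(f)w^{-1}$ is a bounded element of $\M$ by (S3).

As $v_+>0$, every $f\in C_c^\infty$ is of the form $f_1+if_2$ with $f_1,f_2$ left. By the identity theorem, $F$ vanishes for all such $f$, and in particular for right $f$. For these, $W^\sharp(f)$ commutes with $Gw$. Thus $\mathcal G_\psi$ is invariant under the diagonal action of $\mathcal R$. By Step 1, $\mathcal G_\psi=\K\otimes E$ for a subspace $E\subset\C^2$. The case $\psi=0$ shows that $w\Omega$ is cyclic.

\emph{Step 3: the graph is not dense.} The space $\mathcal N$ is invariant under $e^{itL}$. For a real Gaussian $g$, put
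\[
\psi_g=\int g(t)e^{-itL}\psi\,dt\in\mathcal N,\qquad\psi'=J\int\overline{g(t+i\beta/2)}\,e^{-itL}\psi\,dt\in\D_{-n}.
\]
Let $\tilde w=e^{-q_+^2}$, and let $G=e^{iX}$ with $X$ a real linear combination of the $q^0_+(t)$. Then $Y=wG^*\tilde w$ has the form required in \eqref{KMS}, with a Schwartz function $\varphi$. So both sides of \eqref{KMS} lie in $\D_n$ and can be paired with $\psi$. This gives $\la\psi_g,Y\Omega\ra=\la\Omega,Y\psi'\ra$, that is,
\[
\la\tilde w\Omega,Gw\psi_g\ra=\la\tilde w\psi',Gw\Omega\ra .
\]
By weak density this holds for all $G\in\M$. Hence the non-zero vector $(\tilde w\Omega,-\tilde w\psi')$ is orthogonal to $\mathcal G_{\psi_g}$. By Step 2, $w\psi_g$ and $w\Omega$ are linearly dependent, so $\psi_g\in\C\Omega$. Now let $g$ tend to the Dirac measure.
\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
Let $X'$ stand for any $a_0^\out(f)$ with $f$ living on $(-\infty,r)$, and $X''$ for any $a^\inn_0(f)$ with $f$ living on $(s,\infty)$. All these operators commute, and $X'Q_r^0=X''P_s^0=0$. Let $Y\in\Sm$. A product of such operators annihilates $Q^0_rYP^0_s$ if it contains an $X'$. Otherwise it turns $Q^0_rYP^0_s$ into
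\[
\big(\ad_{X_1''}\cdots\ad_{X''_j}(Q^0_rY)\big)P^0_s\in\Sm .
\]
The difference $\check l^\inn-\check l^\out$ is the non-zero constant $i\sqrt{2\pi}\,v(0)$. A test function living on $(s,r)$ therefore writes each $K_j$ as a sum $X'+X''$. Then every $a(f)$ is such a sum, with test functions of norm at most $C\|f\|$.

So all products of the $K_j$ and $a(f)$ are bounded on $Q^0_rYP^0_s$ and on its multiple commutators. Normal ordering extends this to products containing creation operators. Thus $Q^0_rYP^0_s\in\Sm^\flat$, continuously in $Y$.

It follows that $\Xi_t=U_tQ^0_rU_t^*\,U_{-t}P^0_sU_{-t}^*$ is polynomially bounded in $\Sm^\flat$. We also know that $\Xi_t-\Xi=O(t^{-\infty})$ in $\Sm$. Apply
\[
\|X_1\cdots X_j\phi\|^2\le\|\phi\|\,\|X_j\cdots X_1X_1\cdots X_j\phi\|
\]
to vectors in the range of $\Xi_{t+1}-\Xi_t$ and of its multiple commutators. This shows that $\Xi_t$ converges in $\Sm^\flat$.

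For $Y\in\Sm^\flat$ and linear $X$ we have $[X,e^{itL^0}Y]=e^{itL^0}([X,Y]+\tilde XY)$, with $\tilde X$ invariant and linear. The bracket is again in $\Sm^\flat$. By induction $e^{itL^0}\Xi\in\Sm$, and hence $e^{itL}\Xi\in\Sm$.

For compactness, let $\delta>0$ and fix $t$ with $\|\Xi-\Xi_t\|\le\delta$. Cut the line into four intervals at $s$, $s_0=(s+r)/2$ and $r$. Choose a finite-dimensional $\mathfrak e\subset L^2(\R)$, spanned by functions that each live on one of these intervals, with two properties:
\begin{itemize}
\item it contains the three pieces of $l^\out$ below $r$ and the three pieces of $l^\inn$ above $s$;
\item the test functions of $q^0_\pm(t')$, $|t'|\le t$, are within $\delta/t$ of $\mathfrak e$.
\end{itemize}
Let $\Pi'$ and $\Pi''$ be the vacuum projections of the parts of $\mathfrak e^\perp$ living below and above $s_0$. They commute with $P_s^0$ and $Q_r^0$, and $\Pi'Q^0_r=Q_r^0$, $\Pi''P_s^0=P^0_s$. By \eqref{comm}, their commutators with $U_{\pm t}$ have norm at most $C\delta$. Hence $\|(1-\Pi'\Pi'')\Xi\|\le C\delta$, uniformly in $V$.

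The range of $\Pi'\Pi''$ is $L^2(\R^d)$ tensored with the Fock space over $\mathfrak e\otimes\C^d$. Since $\Xi\in\Sm^\flat$, both $K$ and the number operator are bounded on $\Pi'\Pi''\Xi$. Rellich's theorem now gives the assertion for $\|\psi\|_\K\le1$. Finally, by (S3), the norm of $1_{|x|\le R}\Xi1_{|x|>R'}$ from $\K_{-n}$ to $\K$ tends to zero as $R'\to\infty$, uniformly in $V$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coercive}]
For $m\ge n$ and $y\in\R^d$ put
\[
e_{m,y}(\chi)=\min_{c\in\C}\|\la x-y\ra^{-m}(\chi-c\,\Omega_0)\|^2 .
\]
The component $\chi^\perp$ contributes $C\|\chi^\perp\|^2$ to $\int e_{m,y}\,dy$. The component $g$ contributes a constant times $\iint\rho(x-x')|g(x)-g(x')|^2dx\,dx'$, where $\rho=\la\cdot\ra^{-2m}*\la\cdot\ra^{-2m}$. This kernel is positive and has a finite second moment. By Plancherel's theorem,
\begin{equation}\label{equiv}
C_m^{-1}\En(\chi)\le\int e_{m,y}(\chi)\,dy\le C_m\En(\chi).
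\end{equation}
If $Y\Omega_0=0$, then (S3) gives $\|\la x-y\ra^{-n}Y\chi\|^2\le C\|Y\|_n^2\,e_{n,y}(\chi)$. Integration over $y$ proves \eqref{rel}.

Next we show that for every $\delta>0$ there is a $T\in\mathbb N$ such that, for all $V\in\V$ and $\psi=S\chi\in\K$,
\begin{multline}\label{local}
e_{n+1,0}(\chi)\le\delta\,e_{n,0}(\chi)\\
+T\sum_{j=1}^T\Big(\|(1-P_{-j})\psi\|^2_{\K_{-n}}+\|(1-Q_j)\psi\|_{\K_{-n}}^2\Big).
\end{multline}
Suppose not. For each $T$ take a counterexample $(V_T,\chi_T)$ with $e_{n+1,0}(\chi_T)=1$. By Lemma \ref{equil}, subtracting a multiple of $\Omega_0$ from $\chi_T$ changes no term of \eqref{local}. So we may assume that $\chi_T\in\K_{-n}$ and $\|\chi_T\|^2_{\K_{-n}}\le1/\delta$.

For every $j$, the vectors $(1-P_{-j})\psi_T$ and $(1-Q_j)\psi_T$ tend to zero in $\K_{-n}$. In particular $\psi_T-Q_1P_{-1}\psi_T\to0$. By Lemma \ref{smooth}, a subsequence of $\psi_T$ converges locally in norm. It then converges in $\K_{-n-1}$, to some $\psi\in\K_{-n}$. We may also assume that $V_T\to V$.

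By strong continuity in $V$ and by monotonicity in $s$, the limit $\psi$ is fixed by all $P_s$ and $Q_s$ belonging to $V$. Moreover $\psi=Q_1P_{-1}\psi\in\D_{-n}$. Lemma \ref{liouville} gives $S^{-1}\psi\in\C\Omega_0$. This contradicts $e_{n+1,0}(S^{-1}\psi)=1$, and \eqref{local} is proved.

By covariance, \eqref{local} holds with all weights centered at any $y\in\R^d$. Integrate over $y$ and use \eqref{equiv}. For small $\delta$ the first term on the right can be absorbed. By monotonicity in $j$,
\[
\En(\chi)\le C\big(\|(1-P_{-T})\psi\|^2+\|(1-Q_T)\psi\|^2\big).
\]
The bracket is at most $3\ell(\psi)^2$, because
\begin{equation}\label{loss}
\ell(\psi)^2=\|(1-P_{-T})\psi\|^2+\|(1-Q_T)P_{-T}\psi\|^2 .
\end{equation}
This proves \eqref{coer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Take $T$ from Lemma \ref{coercive}. Combining \eqref{rel} and \eqref{coer} gives
\begin{equation}\label{key}
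\|Y\psi\|\le C\|Y\|_n\,\ell(\psi)\qquad\text{if }Y\in\Sm,\ Y\Omega=0 .
\end{equation}
Put $t_j=(j+\frac12)\tau$, $P^{(j)}=P_{t_j-T}$ and $\Xi^{(j)}=Q_{t_j+T}P^{(j)}$. By Lemma \ref{proj},
\[
Z^m=e^{-im\tau L}\,\Xi^{(m-1)}\cdots\Xi^{(0)} .
\]
In particular $Z\in\Sm$, by Lemma \ref{smooth}.

(1) Let $\psi_0=P_0\psi_0$ and $\phi=Q_0\phi$ be unit vectors. Put $\psi_{j+1}=\Xi^{(j)}\psi_j$ and $\ell_j^2=\|\psi_j\|^2-\|\psi_{j+1}\|^2$, so that $\sum_j\ell_j^2\le1$. The vector $\phi'=e^{im\tau L}\phi$ is fixed by $Q_{t_j+T}$ for $j<m$, and $\psi_0$ is fixed by $P^{(0)}$. Telescoping gives
\begin{equation}\label{tele}
\la\phi,(e^{-im\tau L}-Z^m)\psi_0\ra=\sum_{j=1}^{m-1}\la\phi',(1-P^{(j)})\psi_j\ra .
\end{equation}

Let $i\ge j\ge1$, and put $s=(i-j+1)\tau-T$. The operator $(1-P^{(i)})\Xi^{(j-1)}$ is the time translate by $t_{j-1}$ of
\[
(1-P_s)Q_TP_{-T}=[Q_T,P_s]P_{-T}.
\]
This operator annihilates $\Omega$. By Lemma \ref{proj}(3) and \eqref{key},
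\[
\|(1-P^{(i)})\psi_j\|\le C_N\big((i-j+1)\tau\big)^{-N}\ell_{j-1}.
\]
Now decompose $1-P^{(j)}=\sum_{i\ge j}E_i$ into the mutually orthogonal projections $E_i=P^{(i+1)}-P^{(i)}\le1-P^{(i)}$. For $N\ge2$, Young's inequality bounds \eqref{tele} by
\[
C_N\tau^{-N}\sum_{j\ge1}\sum_{i\ge j}(i-j+1)^{-N}\|E_i\phi'\|\,\ell_{j-1}\le C_N'\tau^{-N}.
\]

(2) In this part the constants depend on $\tau$. Let $\psi=S\chi$ and $\psi'=e^{-i\tau L/2}\psi$. Then
\[
2\Re\la\chi,B\chi\ra=\ell(\psi')^2+\|(1-Z)\psi\|^2 .
\]
By \eqref{loss} and Lemma \ref{proj}(1), $\ell(\psi)^2$ is a sum of two terms $\|Y\psi'\|^2$ with $Y\in\Sm$ and $Y\Omega=0$. So \eqref{key} gives $\ell(\psi)\le C\ell(\psi')$, and the lower bound in \eqref{ell} follows from \eqref{coer}. In the same way $\ell(\psi')^2$ is a sum of two terms $\|Y\psi\|^2$. Hence \eqref{rel} gives
\begin{equation}\label{upper}
\Re\la\chi,B\chi\ra\le C\En(\chi).
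\end{equation}

Put $\phi^0=\phi-\phi^\perp$ and $\chi^0=\chi-\chi^\perp$, and write
\[
\la\phi,B\chi\ra=\la\phi^\perp,B\chi\ra+\la B^*\phi^0,\chi^\perp\ra+\la\phi^0,B\chi^0\ra .
\]
Since $B\Omega_0=B^*\Omega_0=0$, the first two terms are at most $C\En(\phi)^{1/2}\En(\chi)^{1/2}$ by \eqref{rel}. The third term is where the absence of equilibrium currents enters. We have $JZJ=Z$ and $\Theta Z\Theta=Z^*$. So the unitary $\Theta J$ conjugates $B$ into $B^*$, and it fixes every vector $g\,\Omega_\h$. The compression of $B$ to these vectors is therefore self-adjoint, and it is non-negative. The Cauchy--Schwarz inequality and \eqref{upper} bound the third term.
\end{proof}

\appendix
\section{Perturbation of KMS Vectors}
The following result is due to Araki; see \cite[Section 5.4.1]{BR} and \cite[Section 5]{DJP}.

\begin{Thm}\label{araki}
Let $\Omega_0$ be cyclic and separating for a von Neumann algebra $\mathcal A$, with modular conjugation $J$ and modular operator $e^{-\beta L^0}$. Let $W\in\mathcal A$ be self-adjoint and $\sigma\in\R$. Then
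\[
\Omega_\sigma=e^{-\beta(L^0+\sigma W)/2}\Omega_0
\]
is well defined, cyclic and separating. Its modular conjugation is $J$, and its modular operator is $e^{-\beta L_\sigma}$ with $L_\sigma=L^0+\sigma(W-JWJ)$. Moreover,
\[
\partial_\sigma\Omega_\sigma=-\int_0^{\beta/2}e^{-rL_\sigma}W\Omega_\sigma\,dr .
\]
\end{Thm}
The last formula is the first order term of Araki's convergent expansion, combined with the chain rule for successive perturbations.

\end{document}
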